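\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\HP{\mathbb{HP}}
\def\tf{\widetilde f}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}

\title[Submersions, wrong-way classes and scalar curvature]{Riemannian submersions, wrong-way classes and scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the scalar curvature of a closed spin manifold can be made arbitrarily large while a map to a fixed Riemannian manifold, free to move in its homotopy class, stays $1$-Lipschitz. For a $2$-connected map from dimension $n\ge5$ to dimension at most $n+4$, this happens if and only if the image of the Dirac class in real $K$-homology vanishes. For a submersion with simply connected fibers, the index of the vertical Dirac family is therefore the only obstruction. For maps that lift to a torus bundle we find a further obstruction, which the Dirac spectrum does not see. We compute the optimal curvature bound for every map from a $2$-connected manifold of dimension at least five to a product of spheres and complex projective spaces. We also answer a question of Riedler and Tony on submersions.
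\end{abstract}

\maketitle

\section{Introduction}

The Dirac operator of a closed spin manifold $M$ defines a class $[M]$ in real $K$-homology which does not depend on the metric. For a submersion $p:M\to B$ of spin manifolds, the wrong-way functoriality of Connes and Skandalis \cite{CS84} splits this class into a vertical and a horizontal part. On the base this gives
\begin{equation}\label{eq:fact}
p_*[M]=\Ind(S)\cap[B],
\end{equation}
where $S$ is the family of Dirac operators along the fibers. Kaad and van Suijlekom \cite{KvS18} showed that for a Riemannian submersion the splitting holds for the operators themselves, up to a term given by the curvature $\Omega$ of the submersion. Their aim was to retain the metric information that is lost in passing to $KK$-classes.

This leads to the opposite question: how much of the metric geometry of a map does its $KK$-class determine? We study this for scalar curvature. Given a map $f:M\to B$ to a Riemannian manifold, put
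\[
\sigma(f)=\sup\big\{\min\scal_g \;:\; f'\simeq f,\ \ f':(M,g)\to B\text{ is $1$-Lipschitz}\big\}.
\]
This is a version for homotopy classes of Gromov's maximal scalar curvature \cite[Section 5.4.1]{Gro23}. If the fibers of a submersion $p$ carry a family of metrics of positive scalar curvature, then $\Ind(S)=0$, and shrinking the fibers gives $\sigma(p)=\infty$. One would like to know whether the vanishing of the class is already enough, and what $\sigma$ is when the class does not vanish. When $B$ is a point and $M$ is simply connected of dimension at least five, the answer is Stolz's theorem \cite{Sto92}.

Upper bounds have been studied extensively. Llarull proved that $\sigma(f)\le m(m-1)$ for maps to the unit $m$-sphere of non-zero degree or $\widehat A$-degree \cite{Lla98,Lla96}. Goette and Semmelmann \cite{GS02} treated targets with nonnegative curvature operator and non-zero Euler characteristic. Tony \cite{Ton25} allowed coefficients in the group $C^*$-algebra of $\pi_1(M)$, and Riedler and Tony \cite{RT26} determined the case of equality. Spectral flow and families of twisted Dirac operators have been used for odd spheres and products of convex hypersurfaces \cite{LSW24,LZ26,FSS26}, and for maps of non-zero degree to all compact symmetric spaces \cite{CLTZ26}. Each of these results derives a bound from one non-zero index. They do not say whether all obstructions have been found, or whether the bound is optimal for a given map.

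\medskip

Our main result, Theorem \ref{thm:main}, is a converse to these theorems. If $\dim M=n\ge5$ and $f$ is $2$-connected, then the number $\sigma(f)$ depends only on the class of $(M,f)$ in connective real $K$-homology. If moreover $\dim B\le n+4$, then
\[
\sigma(f)=\infty\quad\Longleftrightarrow\quad f_*[M]=0\ \text{ in } KO_n(B).
\]
For a submersion with simply connected fibers the condition is $\Ind(S)=0$, with no restriction on the dimension of the base relative to that of the fiber.

The equivalence fails for general $f$. If $f$ has a lift $\tf$ to a principal torus bundle $P\to B$, then the obstruction is the finer class $\tf_*[M]\in KO_n(P)$, although no Lipschitz bound is imposed on $\tf$. Theorem \ref{thm:main} covers this situation as well. For the Hopf fibration $S^5\to\CP^2$ the Dirac operator can have an arbitrarily large spectral gap, and yet $\sigma=24$.

In Theorem \ref{thm:exact} we compute $\sigma$ exactly when $B=\prod B_i$ is a product of round spheres and complex projective spaces:
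\[
\sigma(f)=\min\Big\{\sum_{i\in I}\scal_{B_i}\;:\;\alpha_I\neq0\Big\},
\]
where the $\alpha_I$ are $\alpha$-invariants of fibers of $\tf$ and of its components. This determines $\sigma$ on all homotopy groups of spheres and complex projective spaces in degrees $n\geq 5$. Finally, Theorem \ref{thm:RT} shows that the index hypothesis in the rigidity theorem of \cite{RT26} cannot be replaced by the absence of positive scalar curvature on the fibers. This answers the question raised there.

The lower bounds rest on the surgery construction of Gromov and Lawson \cite{GL80}, whose use in such quantitative questions is due to Gromov \cite{Gro23}, and on the descriptions of connective $K$-homology by Stolz, Jung and F\"uhring. For round factors, the upper bound is the family argument cited above, carried out with real coefficients.

Three things are not proved here. We do not produce fiberwise metrics of positive scalar curvature, since the map is allowed to move in its homotopy class. For general $P$ of dimension greater than $n+4$, a gap remains between connective and periodic $K$-homology. We also give no converse when the cokernel of $\pi_2(f)$ has torsion.

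\section{Riemannian submersions and surgery}

Manifolds are smooth and closed unless stated otherwise, and $B$ is a connected Riemannian manifold. We write $|\cdot|$ for the operator norm of a linear map. A map of connected spaces is \emph{$2$-connected} if it is bijective on $\pi_1$ and surjective on $\pi_2$.

\begin{defn}
For a continuous map $f:M\to B$, let $\sigma(f)$ be the supremum of $\min\scal_g$ over all metrics $g$ on $M$ and all smooth maps $f'$ homotopic to $f$ with $|df'|_g\le1$.
\end{defn}

Rescaling $g$ shows that $\sigma(f)\in[0,\infty]$. It also shows that $\sigma(f)\ge s/C^2$ whenever $\scal_g\ge s>0$ and $|df'|_g\le C$.

We fix a principal bundle $\pi:P\to B$ whose structure group is a torus $T$. The case where $T$ is trivial and $P=B$ is included. For $\xi\in\Omega^{\mathrm{spin}}_n(P)$ with $n\ge2$, let $\sigma(\xi)$ be the supremum of $\sigma(\pi\circ h)$ over all non-empty representatives $h:N\to P$ of $\xi$. Reversing orientations and taking disjoint unions gives
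\begin{equation}\label{eq:ultra}
\sigma(-\xi)=\sigma(\xi),\qquad \sigma(\xi+\xi')\ge\min\{\sigma(\xi),\sigma(\xi')\}.
\end{equation}
A small sphere with a constant map shows that $\sigma(0)=\infty$. Hence the classes with $\sigma=\infty$ form a subgroup.

We will use the following case of O'Neill's formula \cite[Chapter 9]{Bes87}. Let $N\to X$ be a bundle with connection over a Riemannian manifold, whose compact structure group acts isometrically on the fiber $F$. The submersion metric whose fibers are scaled by $\epsilon$ has scalar curvature
\begin{equation}\label{eq:oneill}
\scal_X+\epsilon^{-2}\scal_F-\tfrac14\epsilon^2\|\Omega\|^2,
\end{equation}
where $\Omega$ is the curvature form of \cite{KvS18} for $\epsilon=1$.

Let $ko$ denote connective real $K$-theory. We need the following description of the kernel of the Atiyah--Bott--Shapiro map. Part (1) is from \cite{Sto94}. Part (2) is due to Jung, see \cite[Theorem 4.11]{RS01} and \cite{Fuh13}.

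\begin{thm}[Stolz, Jung, F\"uhring]\label{thm:SJF}
Let $\xi$ lie in the kernel of $\Omega_n^{\mathrm{spin}}(P)\to ko_n(P)$.
\begin{enumerate}
\item An odd multiple of $\xi$ is represented by an $\HP^2$-bundle with structure group $PSp(3)$, together with a map to $P$ that factors through its base.
\item There are spin manifolds $Q_1,Q_2,\dots$ of positive scalar curvature such that some multiple $2^j\xi$ vanishes in spin bordism with Baas--Sullivan singularities $Q_1,Q_2,\dots$
\end{enumerate}
\end{thm}

The vanishing in (2) means the following \cite{Baa73}. There are a compact spin manifold with faces $W$ and a map $H:W\to P$. One face $\partial_0W$ is disjoint from the others and represents $2^j\xi$. The remaining, finitely many, faces have compatible decompositions
\[
\bigcap_{i\in I}\partial_iW\cong Q_I\times W_I,\qquad Q_I=\prod_{i\in I}Q_i,
\]
and on $\partial_iW$ the map $H$ is constant along $Q_i$.

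\begin{prop}\label{prop:kernel}
Every $\xi$ in the kernel of $\Omega_n^{\mathrm{spin}}(P)\to ko_n(P)$ satisfies $\sigma(\xi)=\infty$.
\end{prop}

\begin{proof}
Since the classes with $\sigma=\infty$ form a subgroup, it suffices to treat the two coprime multiples in Theorem \ref{thm:SJF}. In case (1) we let $\epsilon\to0$ in \eqref{eq:oneill}. This does not change the Lipschitz constant of a map that factors through the base.

In case (2) we collapse the factors $Q_i$ by the method of Cheeger and Gromov \cite{CG86}. Choose collars of the faces $\partial_iW$, $i\ge1$, that are compatible with the decompositions and disjoint from $\partial_0W$. Let $t_i:W\to[0,1]$ be the collar coordinates, extended by $1$. Then
\[
U_I=\{t_i<1\text{ for all } i\in I\}\cong Q_I\times V_I,
\]
and all $t_j$ are constant along $Q_I$. After a homotopy, so is $H$.

Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,2/3]$ and to $0$ near $1$. The functions $\chi_I=\prod_{i\in I}\chi(t_i)\prod_{i\notin I}(1-\chi(t_i))$ form a partition of unity subordinate to the $U_I$. Fix metrics $g_{Q_i}$ of positive scalar curvature and arbitrary metrics $g_{V_I}$, and put
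\[
g=\sum_I\chi_I\Big(g_{V_I}+\sum_{i\in I}g_{Q_i}\Big).
\]
On the set where $t_i<2/3$ for all $i\in J$, only terms with $I\supset J$ contribute. So on this set $g$ is the product of $\sum_{i\in J}g_{Q_i}$ with a metric on an open subset of $V_J$. Next, embed $P$ in a Euclidean space, combine smooth approximations of the maps $H|_{V_I}$ using the $\chi_I$, and retract to $P$. This makes $H$ smooth and keeps it constant along $Q_i$ where $t_i<2/3$.

Choose a smooth function $\psi\ge0$ with $\psi(0)=2$, with $\psi'<0$ on $[0,1/3)$ and with $\psi=0$ on $[1/3,1]$. The closed hypersurface $N=\{\sum_i\psi(t_i)=1\}$ is bordant to $\partial_0W$ inside $W$, so it represents $2^j\xi$. If it is empty we are done. Otherwise let $\rho:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,1/3]$ and to $0$ on $[1/2,1]$. Let $g_\epsilon$ be obtained from $g|_N$ by multiplying each $g_{Q_i}$ by $\epsilon^{2\rho(t_i)}$.

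Near a point of $N$, with $J=\{i:t_i\le1/2\}$ at that point, $g_\epsilon$ is a multiply warped product
\[
g_V+\sum_{i\in J}\epsilon^{2\rho(t_i)}g_{Q_i}.
\]
At least one of the numbers $\rho(t_i)$ equals $1$. The first and second derivatives of the logarithms of the warping functions are $O(|\log\epsilon|)$. Therefore
\[
\scal_{g_\epsilon}\ge c\,\epsilon^{-2}-C(1+\log^2\epsilon)
\]
with $c>0$. The norm of $d(\pi\circ H|_N)$ does not depend on $\epsilon$, and the result follows.
\end{proof}

We now show that surgery does not decrease $\sigma$.

\begin{lma}\label{lma:slow}
Let $g_u$ and $f_u:X\to B$, $u\in[0,1]$, be smooth paths of metrics and maps, constant near the endpoints, with $\scal_{g_u}>s$ and $|df_u|_{g_u}<C$. For large $L$, the metric $g_{t/L}+dt^2$ and the map $(x,t)\mapsto f_{t/L}(x)$ on $X\times[0,L]$ satisfy the same two inequalities.
\end{lma}

\begin{proof}
All terms involving a $t$-derivative are $O(1/L)$.
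\end{proof}

\begin{prop}\label{prop:surgery}
Let $N_1$ arise from $N_0$ by a surgery of codimension $q\ge3$, and let $H$ be a map from the trace to $B$. Then $\sigma(H|_{N_1})\ge\sigma(H|_{N_0})$.
\end{prop}

\begin{proof}
Let $0<s<\sigma(H|_{N_0})$. After a homotopy of $H$, there is a metric $g$ on $N_0$ with $\scal_g>s$ for which $f=H|_{N_0}$ is smooth and $|df|\le1$. Let $\Sigma$ be the surgery sphere. We may assume that its tubular neighborhood is parametrized by the exponential map and an orthonormal framing. We may also assume that the restriction $\phi$ of $H$ to the core disc $\Delta$ is smooth and, near $\partial\Delta=\Sigma$, independent of the collar coordinate. Fix a metric $g_\Delta$, of product form near the boundary, so large that $|d\phi|\le1$.

First we form a neck as in \cite{GL80}. Let $r$ be the distance to $\Sigma$. Consider a unit speed curve $(r,t)$ with $r'=-\cos\theta$, $t'=\sin\theta$ and curvature $\kappa=\theta'$. It defines a hypersurface in $N_0\times\R$, whose scalar curvature by the Gauss equation is
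\[
\scal_g+\sin^2\theta\Big(\frac{(q-1)(q-2)}{r^2}+O(r^{-1})\Big)-2\kappa\sin\theta\Big(\frac{q-1}{r}+O(1)\Big).
\]
There is thus an $r_0>0$ such that this is at least $\scal_g$ whenever $r\le r_0$ and $0\le\kappa\le\sin\theta/(4r)$.

Start with $\theta=0$, and bend inside $r_0/2\le r\le r_0$ to a positive angle, so gently that the scalar curvature stays above $s$. Continue along a straight line until $r$ is as small as we wish. Then bend with $\kappa=\sin\theta/(4r)$. Along this arc $r^{1/4}\sin\theta$ is constant, so $\theta$ reaches $\pi/2$ at a positive radius. Cutting $\kappa$ off near both ends of the arc makes the curve smooth. For arbitrarily small $\delta$ we obtain a hypersurface with $\scal>s$ that ends in a cylinder over the tube $X=\{r=\delta\}\cong\Sigma\times S^{q-1}$, with its induced metric $g_\delta$. The projection to $N_0$, followed by $f$, is $1$-Lipschitz on this hypersurface.

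Next we deform the data on $X$. We have
\[
g_\delta=(1+O(\delta))\,(g|_\Sigma+\delta^2g_{S^{q-1}})
\]
as quadratic forms. Hence the maps $f_u(x,v)=f(\exp_x(u\delta v))$, $u\in[0,1]$, are $(1+O(\delta))$-Lipschitz for $g_\delta$. Deform $f_1$ to $f_0$. Then deform $g_\delta$ linearly to $g_\Delta|_\Sigma+\delta^2g_{S^{q-1}}$. The map $f_0$ is $(1+O(\delta))$-Lipschitz for both metrics, and hence for their convex combinations. After multiplication by $\delta^{-2}$, in coordinates on $\Sigma$ dilated by $\delta^{-1}$, these convex combinations converge smoothly and uniformly to products of a flat metric with the unit sphere $S^{q-1}$. Their scalar curvature therefore exceeds $s$ for small $\delta$.

Insert these deformations into the cylinder by Lemma \ref{lma:slow}. Close it with $\Delta\times S^{q-1}$, carrying the metric $g_\Delta+\delta^2g_{S^{q-1}}$ and the map $\phi$. For small $\delta$ we obtain a metric on $N_1$ with $\scal>s$ and a $(1+O(\delta))$-Lipschitz map. Up to homotopy this map is $H$ composed with the retraction of the trace onto $N_0\cup\Delta$, so it is homotopic to $H|_{N_1}$. Letting $\delta\to0$ gives $\sigma(H|_{N_1})\ge s$.
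\end{proof}

\begin{prop}\label{prop:bordism}
Let $M$ be a connected spin manifold of dimension $n\ge5$, and let $\tf:M\to P$ be $2$-connected. Then $\sigma(\pi\circ\tf)=\sigma(\xi)$ for every $\xi\in\Omega_n^{\mathrm{spin}}(P)$ that has the same image in $ko_n(P)$ as $[M,\tf]$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:kernel} and \eqref{eq:ultra} we may take $\xi=[M,\tf]$. Let $W\to P$ be a spin bordism from another representative $(N,h)$ to $(M,\tf)$. The map $M\to P\times B\mathrm{Spin}$ is $2$-connected and $\dim W\ge6$. As in the proof of the bordism theorem \cite[Theorem 4.1]{RS01}, surgeries in the interior therefore make the pair $(W,M)$ $2$-connected, and $W$ is then the trace of a sequence of surgeries on $N$ of codimension at least $3$. Proposition \ref{prop:surgery} gives $\sigma(\pi\circ\tf)\ge\sigma(\pi\circ h)$.
\end{proof}

\section{Spin geometry and families of connections}

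We now turn to upper bounds. For a finite complex $Z$ we denote the slant product by
\[
\langle\cdot,\cdot\rangle:KO^0(P\times Z)\times KO_n(P)\to KO^{-n}(Z).
\]
We write $\iota_d\in KO^d(S^d)$ for the suspension of the unit. Exterior multiplication by $\iota_d$ is injective. Under Bott periodicity, $\pm\iota_{8k}$ is the class of the real half-spinor bundle of $S^{8k}$ minus its rank \cite{LM89}.

Let $M$ be a Riemannian spin $n$-manifold. Let $E$ be a real Euclidean bundle on $M\times Z$ with a continuous family of metric connections along $M$, of curvatures $F_z$. The $\Cl_n$-linear Dirac operators twisted by $E_z$ form a family with index $\langle[E],[M]\rangle$, see \cite{AS71,LM89}. For a $2$-form $F$ on a Euclidean space $V$ with values in skew-adjoint endomorphisms, put
\[
\|F\|_c=\Big\|\sum_{a<b}e_ae_b\otimes F(e_a,e_b)\Big\|.
\]
Here $\{e_a\}$ is an orthonormal basis, and the norm is the $C^*$-norm of $\Cl(V)\otimes\End$. The Lichnerowicz formula gives
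\begin{equation}\label{eq:lich}
\scal_M>4\|F_z\|_c\ \text{ on } M\times Z\quad\Longrightarrow\quad\langle[E],[M]\rangle=0 .
\end{equation}

\begin{lma}\label{lma:convex}
If $A:U\to V$ is linear and $|\Lambda^2A|\le1$, then $\|A^*F\|_c\le\|F\|_c$.
\end{lma}

\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_d\ge0$ be the non-zero singular values of $A$, padded with zeros up to $d=\dim V$. For a suitable orthonormal basis of $V$, the number $\|A^*F\|_c$ is the norm of
\[
K(\lambda)=\sum_{a<b}\lambda_a\lambda_b\,e_ae_b\otimes F(e_a,e_b).
\]
For $\mu\in\{\pm1\}^d$, the element $K(\mu)$ is the image of $K(1,\dots,1)$ under an automorphism of $\Cl(V)$. Since $K$ is affine in each variable, it follows that $\|K(\mu)\|\le\|F\|_c$ on $[-1,1]^d$.

It remains to treat the case $\lambda_1>1$. The point $\mu=(1,\lambda_1\lambda_2,\dots,\lambda_1\lambda_d)$ lies in the cube. Write $K(\mu)=X+Y$, where $X$ collects the terms with $a=1$. Then $K(\lambda)=X+\lambda_1^{-2}Y$ is a convex combination of $K(\mu)$ and $X-Y=-K(-1,\mu_2,\dots,\mu_d)$.
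\end{proof}

\begin{lma}\label{lma:dual}
For every manifold $P$ there are a finite complex $Z$ and a class $w\in KO^0(P\times Z)$ such that $\langle w,\cdot\rangle$ is injective on $KO_n(P)$.
\end{lma}

\begin{proof}
Embed $P$ in $\R^{8k+1}$. Let $Z$ be a large closed ball minus an open tubular neighborhood of $P$, and let $w$ be the pullback of $\iota_{8k}$ under $(x,z)\mapsto(z-x)/|z-x|$. Then $\langle w,\cdot\rangle$ is the Alexander duality isomorphism onto the reduced $KO$-theory of $Z$.
\end{proof}

The first case of the next result uses the argument of Vafa and Witten \cite{VW84}.

\begin{prop}\label{prop:primary}
Let $M$ be spin and let $f:M\to B$. Then $f_*[M]=0$ in $KO_n(B)$ provided one of the following holds:
\begin{enumerate}
\item for every $s$ there are a metric and a smooth $f'\simeq f$ with $|df'|\le1$ and $D_M^2\ge s$;
\item for every $s$ there are a metric and a smooth $f'\simeq f$ with $|\Lambda^2df'|\le1$ and $\scal_M\ge s$.
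\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lma:dual} it suffices to show that $\langle[E],f_*[M]\rangle=0$ for every bundle $E$ on $B\times Z$. Write $E$ as a subbundle of a trivial bundle, smoothly along $B$, and give $E$ and $E^\perp$ the induced connections. The operator $D_{f'^*E_z}\oplus D_{f'^*E_z^\perp}$ differs from a sum of copies of $D_M$ by an endomorphism of norm at most $C|df'|$, where $C$ depends only on $E$. In case (1) it is therefore invertible for all $z$ once $s$ is large. Case (2) follows from \eqref{eq:lich} and Lemma \ref{lma:convex}.
\end{proof}

A lift of $f'$ to $P$ satisfies no useful Lipschitz bound, so this argument does not apply to it. We pass instead to a Riemannian submersion over $M$ that is trivial as a bundle, but whose curvature is pulled back from $P$.

\begin{prop}\label{prop:secondary}
Let $M$ be spin and let $\tf:M\to P$. If $\sigma(\pi\circ\tf)=\infty$, then $\tf_*[M]=0$ in $KO_n(P)$.
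\end{prop}

\begin{proof}
Write $T=(S^1)^r$. Fix a connection on $P$ and the associated submersion metric. Fix also the class $w$ of Lemma \ref{lma:dual}, written as a difference of bundles with connections along $P$. The constants $C$ below depend only on these choices.

Let $f'\simeq\pi\circ\tf$ be $1$-Lipschitz for a metric with $\scal_M\ge s$. By homotopy lifting we may assume that $\tf$ is a smooth lift of $f'$. Give $M'=f'^*P$ the submersion metric of the pulled back connection. The canonical map $\Phi:M'\to P$ is then $1$-Lipschitz. The curvature of $M'\to M$ is $f'^*\Omega$, so $\scal_{M'}\ge s-C$ by \eqref{eq:oneill}.

The lift identifies $M'$ with $M\times T$, in such a way that $\Phi(x,\tau)=\tf(x)\tau$. Give $M'$ a product spin structure. The class $\iota_1\times\iota_7\in KO^0(S^1\times S^7)$ is a difference of bundles, and every connection along $S^1$ is flat. Its pullbacks $v_j$ by the $r$ coordinates $\tau_j:M'\to S^1$ are therefore represented by families of flat bundles on $M'$, however large $d\tau_j$ may be. It follows that
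\[
\Phi^*w\cdot v_1\cdots v_r\in KO^0\big(M'\times Z\times(S^7)^r\big)
\]
is a difference of bundles with $\|F_z\|_c\le C$. For large $s$ its slant product with $[M']$ vanishes by \eqref{eq:lich}.

The cap product of $\tau_1^*\iota_1\cdots\tau_r^*\iota_1$ with $[M\times T]$ is $\pm[M\times\{1\}]$, and $\Phi$ restricts to $\tf$ on $M\times\{1\}$. So this slant product equals $\pm\langle w,\tf_*[M]\rangle\times\iota_7\times\dots\times\iota_7$. Hence $\tf_*[M]=0$.
\end{proof}

For sharp bounds we need families of connections with optimal curvature.

\begin{prop}\label{prop:family}
Let $\pi:S^d\to B$ be the identity of a round sphere, $d\ge1$, or the Hopf fibration $S^{2m+1}\to\CP^m$ onto a Fubini--Study metric. Let $l=8k-d\ge1$. There is a real bundle $E$ on $S^d\times S^l$ with $[E]-\operatorname{rank}E=\pm\iota_d\times\iota_l$, and a family of metric connections along $S^d$, whose curvature at every point is of the form $\pi^*F$ with $4\|F\|_c\le\scal_B$.
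\end{prop}

\begin{proof}
By scaling we may assume that $\pi$ is a Riemannian submersion from the unit sphere. Write points of $S^l$ as $z=(e\sin\varphi,\cos\varphi)$, with $e\in S^{l-1}$ and $0\le\varphi\le\varphi_{\max}$, and let $\varphi_0=\varphi_{\max}/2$ be the angle of the equator. Fix $x_0\in S^d$ and define $h:S^d\times S^l\to S^{8k}$ by
\[
h(x,z)=\begin{cases}(x\cos\varphi,\ e\sin\varphi)&\varphi\le\varphi_0,\\ (x_0|\cos\varphi|,\ e\sin\varphi)&\varphi\ge\varphi_0.\end{cases}
\]
This map has degree $\pm1$, so the pullback $E$ of the real half-spinor bundle has the required class. Connections on $h^*TS^{8k}$ induce connections on $E$.

Suppose that $\nabla^u$, $u\in[0,1]$, is a path of metric connections on $S^d\times\R^{d+1}$, such that the position vector $x$ is parallel for $\nabla^0$ and $\nabla^1$ is the trivial connection. For $\varphi\le\varphi_0$, parallel transport along meridians identifies $h(\cdot,z)^*TS^{8k}$ with
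\[
TS^d\oplus\R^l=(TS^d\oplus\R e)\oplus e^\perp .
\]
Identify $TS^d\oplus\R e$ with $S^d\times\R^{d+1}$ by $e\mapsto-x$. Use $\nabla^{\varphi/\varphi_0}$ on this summand and the trivial connection on $e^\perp$. At $\varphi=0$ the result does not depend on $e$. At $\varphi=\varphi_0$ it is the trivial connection on the pullback by the constant map $h(\cdot,z)$. It therefore extends by trivial connections over the other hemisphere. It remains to choose $\nabla^u$.

Given an orthogonal splitting of $S^d\times\R^{d+1}$ into two subbundles, write the trivial connection as $\nabla^\oplus+\beta$, with $\beta$ off-diagonal. Flatness gives $d^{\nabla^\oplus}\beta=0$ and $\beta\wedge\beta=-F^\oplus$. Hence
\begin{equation}\label{eq:path}
\nabla^\oplus+u\beta\quad\text{has curvature}\quad(1-u^2)F^\oplus .
\end{equation}
For a round sphere we use this path with the splitting $TS^d\oplus\R x$. On spinors each $F^\oplus(e_a,e_b)$ with $a<b$ has norm $1/2$, so $\|F\|_c\le d(d-1)/4$.

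For the Hopf fibration we use the splitting $\C^{m+1}=Q\oplus L$, where $L=\C x$ and $Q$ is the horizontal bundle. Let $\nabla^{L,u}$ be the unitary connection on $L$ given by $\nabla^{L,u}x=u\nabla^Lx$. We first follow $\nabla^Q\oplus\nabla^{L,u}$ from $u=0$ to $u=1$, and then the path \eqref{eq:path}. Every curvature that occurs is $F^Q\oplus uF^L$ with $u\in[0,1]$, multiplied by a number in $[0,1]$.

The connections $\nabla^Q$ and $\nabla^L$ are pulled back from $\CP^m$, so these forms are horizontal. Let $J$ be the complex structure and $\omega$ the K\"ahler form on $Q$. Identifying skew endomorphisms with bivectors, we have for $X,Y\in Q$
\[
F^Q(X,Y)=\pm(X\wedge Y+JX\wedge JY),\qquad F^L(X,Y)=\pm2\omega(X,Y)\,x\wedge Jx .
\]
Thus $\pm F^Q$ is twice the orthogonal projection of $\Lambda^2Q$ onto $\mathfrak u(m)$. An orthonormal basis of $\mathfrak u(m)$ consists of $\omega/\sqrt m$ and an orthonormal basis $\{A_\nu\}$ of $\mathfrak{su}(m)$. A bivector acts on spinors by half its Clifford multiplication $c$. The element whose norm we must estimate is therefore
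\[
K=\pm\sum_\nu c(A_\nu)\otimes c(A_\nu)\pm\frac1m\,c(\omega)\otimes c(\omega)\pm u\,c(\omega)\otimes c(x\wedge Jx).
\]

The complex spinor module of $Q$ is $\bigoplus_j\Lambda^j\C^m$, and $K$ preserves each summand $\Lambda^j\C^m\otimes(\Lambda^{j'}\C^m\otimes\C^2)$. Put $a=|m-2j|$ and $b=|m-2j'|$. On $\Lambda^j\C^m$ the operator $c(\omega)$ has norm $a$, and the Casimir operator of $\mathfrak{su}(m)$ gives
\[
-\sum_\nu c(A_\nu)^2=\frac{4j(m-j)(m+1)}{m}=\frac{m+1}{m}(m^2-a^2).
\]
Commuting skew-adjoint operators satisfy $\pm2XY\le-X^2-Y^2$. On the above summand we thus obtain
\begin{align*}
\|K\|&\le\frac{m+1}{2m}(2m^2-a^2-b^2)+\frac{ab}{m}+a\\
&=m(m+1)-\frac{(a-b)^2}{2m}-\Big(\frac{a^2+b^2}{2}-a\Big).
\end{align*}
The last bracket is nonnegative if $a=0$ or $a\ge2$. If $a=1$, then $b$ is odd, and it is nonnegative again. Hence $4\|K\|\le4m(m+1)=\scal_{\CP^m}$.
\end{proof}

\section{Scalar curvature and the wrong-way class}

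We can now combine the constructions with the obstructions.

\begin{thm}\label{thm:main}
Let $M$ be a connected spin manifold of dimension $n\ge5$. Let $\pi:P\to B$ be a principal torus bundle, possibly $P=B$. Let $\tf:M\to P$ be $2$-connected, and put $f=\pi\circ\tf$.
\begin{enumerate}
\item The number $\sigma(f)$ depends only on the class of $(M,\tf)$ in $ko_n(P)$. It is infinite if this class vanishes, and finite if $\tf_*[M]\ne0$ in $KO_n(P)$.
\item If $\dim P\le n+4$, then $\sigma(f)=\infty$ if and only if $\tf_*[M]=0$ in $KO_n(P)$.
\item If $P=B$ and $\dim B\le n+4$, then $\sigma(f)=\infty$ is also equivalent to each of the two conditions in Proposition \ref{prop:primary}.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Propositions \ref{prop:bordism} and \ref{prop:secondary}.

The cofiber of $ko\to KO$ has homotopy groups only in degrees at most $-4$. Its homology of $P$ in degree $n+1$ therefore vanishes when $\dim P\le n+4$. In that case $ko_n(P)\to KO_n(P)$ is injective, which gives (2).

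If $\sigma(f)=\infty$, then both conditions of Proposition \ref{prop:primary} hold, the first because $D_M^2\ge\frac14\min\scal_M$. Conversely, each of them implies $f_*[M]=0$. So (3) follows from (2).
\end{proof}

Part (3) is a converse of the Lichnerowicz estimate: arbitrarily large spectral gaps relative to $B$ can be exchanged for arbitrarily large scalar curvature.

\begin{cor}
Let $p:M\to B$ be a submersion of spin manifolds, with connected and simply connected fibers of dimension $k$, and let $\dim M\ge5$. Then $\sigma(p)=\infty$ if and only if $\Ind(S)=0$ in $KO^{-k}(B)$.
\end{cor}

\begin{proof}
The map $p$ is $2$-connected. Apply Theorem \ref{thm:main}, Equation \eqref{eq:fact} and Poincar\'e duality on $B$.
\end{proof}

The torus bundle arises as follows. Let $M$ and $B$ be simply connected, and suppose that $H_2(B)/f_*H_2(M)\cong\Z^r$. The quotient map is a class in $H^2(B;\Z^r)$, and so defines a principal $(S^1)^r$-bundle $P$. This class pulls back to zero on $M$, so $f$ has a lift $\tf$. The homotopy sequence shows that $\pi_1(P)=0$ and $\pi_2(P)=f_*\pi_2(M)$. Hence $\tf$ is $2$-connected, and Theorem \ref{thm:main} applies when $M$ is spin and $n\geq5$.

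\medskip

We next compute $\sigma$. Let $\pi:P=\prod_iS^{d_i}\to B=\prod_iB_i$ be a finite product of maps as in Proposition \ref{prop:family}, with arbitrary scales on the factors $B_i$. For a set $I$ of indices, put $P_I=\prod_{i\in I}S^{d_i}$ and $d_I=\dim P_I$. Given a spin $n$-manifold $M$ and a map $\tf:M\to P$, let
\[
\alpha_I=\Big\langle\prod_{i\in I}\iota_{d_i},\ \tf_*[M]\Big\rangle\in KO_{n-d_I}(\mathrm{pt}).
\]
This is the $\alpha$-invariant of a regular fiber $K_I$ of the map $M\to P_I$. In particular $\alpha_\emptyset=\alpha(M)$.

\begin{thm}\label{thm:exact}
Put $\sigma_I=\sum_{i\in I}\scal_{B_i}$ and $\sigma_0=\min\{\sigma_I:\alpha_I\ne0\}$, where $\min\emptyset=\infty$.
\begin{enumerate}
\item If $f'\simeq\pi\circ\tf$ is smooth and $|\Lambda^2df'|_g\le1$, then $\min\scal_g\le\sigma_0$.
\item If $n\ge5$ and $\tf$ is $2$-connected, then $\sigma(\pi\circ\tf)=\sigma_0$.
\end{enumerate}
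\end{thm}

\begin{proof}
For (1) we may assume that $\tf$ is a smooth lift of $f'$. Suppose that $\scal_g>\sigma_I$, and let $E_i$ be the bundles on $S^{d_i}\times S^{l_i}$ given by Proposition \ref{prop:family}. The class $\prod_{i\in I}([E_i]-\operatorname{rank}E_i)$ is an integer combination of the exterior tensor products $\bigotimes_{i\in J}E_i$ with $J\subset I$. By Lemma \ref{lma:convex} and the triangle inequality, their pullbacks to $M$ satisfy $4\|F_z\|_c\le\sigma_I$. By \eqref{eq:lich}, the slant product of this class with $\tf_*[M]$ vanishes. This slant product is $\pm\alpha_I\times\prod_{i\in I}\iota_{l_i}$, so $\alpha_I=0$.

For (2), the stable splitting of a product of spheres shows that the invariants $\alpha_I$ define an isomorphism $ko_n(P)\cong\bigoplus_Iko_{n-d_I}(\mathrm{pt})$. For each $I$ with $\alpha_I\ne0$, consider
\[
N_I=P_I\times K_I\longrightarrow P_I\subset P,
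\]
where every sphere has its bounding spin structure. With a suitable orientation, the $J$-th invariant of $N_I$ is $\alpha_I$ for $J=I$ and zero otherwise. Indeed, for $J\ne I$ a generic fiber is empty or has a bounding sphere as a factor. The union of the $N_I$ therefore has the same class in $ko_n(P)$ as $M$.

Shrink the circles in the Hopf factors of $P_I$ and enlarge the metric of $K_I$. By \eqref{eq:oneill} the scalar curvature of $N_I$ tends to $\sigma_I$, while the map to $B$ stays $1$-Lipschitz. Proposition \ref{prop:bordism} and \eqref{eq:ultra} give $\sigma(\pi\circ\tf)\ge\sigma_0$, and (1) gives equality.
\end{proof}

Suppose that $M$ is $2$-connected, and let $f$ be any map from $M$ to a product of spheres and complex projective spaces. Circle factors may be omitted, since the corresponding components of $f$ are null-homotopic. We regard each $S^2$ as $\CP^1$. Then $f$ lifts to $P$, and the lift is $2$-connected because $P$ is. So Theorem \ref{thm:exact} computes $\sigma(f)$ whenever $n\ge5$. In particular:

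\begin{cor}\label{cor:spheres}
Let $B$ be a round $S^m$ with $m\ge3$, or $\CP^m$ with $m\ge1$, and let $f\in\pi_n(B)$ with $n\ge5$. Then $\sigma(f)=\scal_B$ if a regular fiber of the lift $\tf:S^n\to S^d$ has non-zero $\alpha$-invariant, and $\sigma(f)=\infty$ otherwise.
\end{cor}

Riedler and Tony \cite[Section 1]{RT26} ask whether the index hypothesis in their rigidity theorem can be replaced by a geometric condition on the fibers, and they point to a similar question of Gromov. Let $B$ have nonnegative curvature operator and positive Ricci curvature. Let $p:M\to B$ be a $1$-Lipschitz submersion with $\scal_M\ge\scal_B\circ\,p$, whose fibers admit no metric of positive scalar curvature. Can $p$ fail to be a Riemannian submersion?

It can, and there is not even an upper bound for the scalar curvature. Here the map is not allowed to move, so we argue directly. The starting point is Rosenberg's observation on products of exotic $4$-manifolds with a circle \cite{Ros07}.

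\begin{thm}\label{thm:RT}
Let $F=K3\#\overline{\CP^2}$ and $m\ge2$. Then $F$ admits no metric of positive scalar curvature. Nevertheless, for every $s$ there is a metric on $F\times S^m$ with $\scal>s$ for which the projection $p$ onto the unit sphere satisfies $|dp|<1$.
\end{thm}

\begin{proof}
The manifold $F$ is a K\"ahler surface with $b^+=3$, which gives the first claim \cite{Wit94}. By \cite{Wal64} it is $h$-cobordant to $F'=3\CP^2\#20\overline{\CP^2}$, which has a metric of positive scalar curvature \cite{GL80}. Since the Whitehead group of $\Z$ vanishes, the $s$-cobordism theorem gives $F'\times S^1\cong F\times S^1$. This lifts to a diffeomorphism $\Psi:F'\times\R\to F\times\R$ that commutes with integer translations. Choose an integer $c$ such that $\Psi$ changes the $\R$-coordinate by at most $c-2$.

For a large integer $\ell$, let $\Sigma_\ell$ be the round $m$-sphere of intrinsic diameter $\ell$, with polar coordinates $(t,v)\in(0,\ell)\times S^{m-1}$. We construct a diffeomorphism $\Theta:F'\times\Sigma_\ell\to F\times\Sigma_\ell$. On the region $c\le t\le\ell-c$ we take $\Psi\times\mathrm{id}_{S^{m-1}}$.

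Let $U\subset F\times\R$ be the compact region between $F\times\{1\}$ and $\Psi(F'\times\{c\})$. Its complement consists of two product ends, so $U$ is an $h$-cobordism from $F$ to $F'$. The part of $F\times\Sigma_\ell$ that remains to be covered near the pole $t=0$ is
\[
X=(F\times D^m)\cup(U\times S^{m-1}).
\]
Now $U\times D^m$ is a simply connected $h$-cobordism relative to the boundary between $X$ and $F'\times D^m$, of dimension at least $7$. By the $h$-cobordism theorem, $\Theta$ extends over the cap $t\le c$. The other cap is treated in the same way. Since $\Psi$ is periodic, both extensions can be chosen independently of $\ell$ in normal coordinates at the poles.

Fix any metric on $F$. For the product metrics, $|d\Theta|$ is bounded independently of $\ell$. On the caps this holds because the metrics converge as $\ell\to\infty$. On the middle region it holds because $\Psi$ is periodic, and because the spheres of latitude at $t,t'\in[2,\ell-2]$ with $|t-t'|\le c$ have uniformly comparable radii.

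Transport the product metric of $F'\times\Sigma_\ell$ to $F\times S^m$ by $\Theta$. Its scalar curvature is at least $\min\scal_{F'}>0$, and the projection onto the unit sphere satisfies $|dp|<C/\ell$. Multiplying the metric by $(C/\ell)^2$ and taking $\ell$ large proves the theorem.
\end{proof}

\begin{rem}
The Hopf maps illustrate Corollary \ref{cor:spheres}. The suspended Hopf map $S^{m+1}\to S^m$, $m\ge4$, has as its fiber a circle with the non-bounding spin structure. So $\sigma=m(m-1)$ for the unit sphere, although the obstruction has order two. All suspensions of the quaternionic and octonionic Hopf maps have $\sigma=\infty$.

For the Hopf fibration $\pi:S^5\to\CP^2$ the lift is the identity, so $\sigma(\pi)=\scal_{\CP^2}=24$. By \eqref{eq:oneill}, the Berger metrics approach this value from below, and the deficit is exactly the curvature term $\frac14\epsilon^2\|\Omega\|^2$. The spin structure of $S^5$ is not projectable, so all Dirac eigenvalues of these metrics tend to infinity in absolute value as $\epsilon\to0$ \cite{AB98}. In particular $\pi_*[S^5]=0$ by Proposition \ref{prop:primary}. Thus neither this class nor the size of the spectral gap accounts for the bound $24$, and the torus bundle in Theorem \ref{thm:main} cannot be dispensed with.
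\end{rem}

\begin{thebibliography}{CLTZ26}

\bibitem[AB98]{AB98} B.~Ammann and C.~B\"ar, The Dirac operator on nilmanifolds and collapsing circle bundles, \emph{Ann. Global Anal. Geom.} 16 (1998).

\bibitem[AS71]{AS71} M.~F. Atiyah and I.~M. Singer, The index of elliptic operators V, \emph{Ann. of Math.} 93 (1971).

\bibitem[Baa73]{Baa73} N.~A. Baas, On bordism theory of manifolds with singularities, \emph{Math. Scand.} 33 (1973).

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[CLTZ26]{CLTZ26} S.~Cecchini, S.~Lockman, T.~Tony and R.~Zeidler, Scalar curvature rigidity for compact symmetric spaces, arXiv:2612.31341.

\bibitem[CG86]{CG86} J.~Cheeger and M.~Gromov, Collapsing Riemannian manifolds while keeping their curvature bounded I, \emph{J. Differential Geom.} 23 (1986).

\bibitem[CS84]{CS84} A.~Connes and G.~Skandalis, The longitudinal index theorem for foliations, \emph{Publ. Res. Inst. Math. Sci.} 20 (1984).

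\bibitem[FSS26]{FSS26} G.~Frenck, T.~Schick and L.~Sch\"onlinner, Scalar curvature rigidity for products of convex hypersurfaces and even dimensional manifolds, arXiv:2607.09472.

\bibitem[F\"uh13]{Fuh13} S.~F\"uhring, A smooth variation of Baas--Sullivan theory and positive scalar curvature, \emph{Math. Z.} 274 (2013).

\bibitem[GS02]{GS02} S.~Goette and U.~Semmelmann, Scalar curvature estimates for compact symmetric spaces, \emph{Differential Geom. Appl.} 16 (2002).

\bibitem[Gro23]{Gro23} M.~Gromov, Four lectures on scalar curvature, in \emph{Perspectives in scalar curvature}, World Scientific, 2023; arXiv:1908.10612.

\bibitem[GL80]{GL80} M.~Gromov and H.~B. Lawson, The classification of simply connected manifolds of positive scalar curvature, \emph{Ann. of Math.} 111 (1980).

\bibitem[KvS18]{KvS18} J.~Kaad and W.~D. van Suijlekom, Riemannian submersions and factorization of Dirac operators, \emph{J. Noncommut. Geom.} 12 (2018).

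\bibitem[LM89]{LM89} H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem[LSW24]{LSW24} Y.~Li, G.~Su and X.~Wang, Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization, \emph{Sci. China Math.} 67 (2024).

\bibitem[Lla96]{Lla96} M.~Llarull, Scalar curvature estimates for $(n+4k)$-dimensional manifolds, \emph{Differential Geom. Appl.} 6 (1996).

\bibitem[Lla98]{Lla98} M.~Llarull, Sharp estimates and the Dirac operator, \emph{Math. Ann.} 310 (1998).

\bibitem[LZ26]{LZ26} S.~Lockman and R.~Zeidler, Scalar curvature rigidity for products of convex hypersurfaces, arXiv:2606.15710.

\bibitem[RT26]{RT26} O.~Riedler and T.~Tony, Scalar-rigid submersions are Riemannian products, arXiv:2601.14117.

\bibitem[Ros07]{Ros07} J.~Rosenberg, Manifolds of positive scalar curvature: a progress report, \emph{Surv. Differ. Geom.} 11 (2007).

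\bibitem[RS01]{RS01} J.~Rosenberg and S.~Stolz, Metrics of positive scalar curvature and connections with surgery, in \emph{Surveys on surgery theory}, Vol.~2, Princeton University Press, 2001.

\bibitem[Sto92]{Sto92} S.~Stolz, Simply connected manifolds of positive scalar curvature, \emph{Ann. of Math.} 136 (1992).

\bibitem[Sto94]{Sto94} S.~Stolz, Splitting certain $M\mathrm{Spin}$-module spectra, \emph{Topology} 33 (1994).

\bibitem[Ton25]{Ton25} T.~Tony, Scalar curvature rigidity and the higher mapping degree, \emph{J. Funct. Anal.} 288 (2025).

\bibitem[VW84]{VW84} C.~Vafa and E.~Witten, Eigenvalue inequalities for fermions in gauge theories, \emph{Comm. Math. Phys.} 95 (1984).

\bibitem[Wal64]{Wal64} C.~T.~C. Wall, On simply-connected $4$-manifolds, \emph{J. London Math. Soc.} 39 (1964).

\bibitem[Wit94]{Wit94} E.~Witten, Monopoles and four-manifolds, \emph{Math. Res. Lett.} 1 (1994).

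\end{thebibliography}

\end{document}
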